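\documentclass[reqno]{amsart}
\usepackage{enumerate}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\eps{\varepsilon}
\def\e{\mathrm{e}}
\def\dif{\mathrm{d}}
\def\1{\mathbf{1}}
\def\mR{\mathbb{R}}
\def\mP{\mathbb{P}}
\def\mE{\mathbb{E}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cB{\mathcal{B}}
\def\cV{\mathcal{V}}
\def\sL{\mathscr{L}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}

\title[Volume growth for non-local Dirichlet forms]{Volume growth, explosion and escape rate\\ for non-local Dirichlet forms}
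\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Grigor'yan's volume test for stochastic completeness for all regular symmetric Dirichlet forms without killing. Diffusion and jumps of infinite activity may both be present, and only the outward jumps have to be adapted to the distance. We also find the escape rate that a given volume bound allows, with the optimal constant. Both results are obtained by applying the superposition principle for non-local Fokker-Planck equations to the current of the resolvent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $M$ be a geodesically complete Riemannian manifold, $\rho$ the distance from a fixed point, $V(r)$ the volume of $\{\rho\leq r\}$, and $X$ the diffusion generated by $\Delta$. Grigor'yan \cite{Gr86} proved that $X$ does not explode if
\begin{align}\label{Gr}
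\int^\infty\frac{r\,\dif r}{\log V(r)}=\infty.
\end{align}
No curvature bound is needed, and model manifolds show that the test is sharp (see \cite{Gr99}). Sturm \cite{St} extended it to strongly local Dirichlet forms. The test also has a quantitative version. After work of Grigor'yan and Hsu \cite{GH}, Hsu and Qin \cite{HQ} showed that for some constant $C$, almost surely,
\begin{align}\label{HQ}
\int^{\rho(X_t)}\frac{r\,\dif r}{\log V(r)+\log\log r}\leq Ct\quad\text{for all large }t.
\end{align}
Ouyang \cite{Ou} carried this over to strongly local forms.

\medskip

Less is known for processes with jumps. Consider a symmetric jump kernel $j(x,\dif y)$ on a metric measure space, with $\sup_x\int(1\wedge d(x,y)^2)j(x,\dif y)<\infty$. Grigor'yan, Huang and Masamune \cite{GHM} proved non-explosion when
\begin{align}\label{GHM}
\liminf_{r\to\infty}\frac{\log V(r)}{r\log r}
\end{align}
is smaller than $1/2$. Masamune, Uemura and Wang \cite{MUW} showed that it is enough for \eqref{GHM} to be finite, and they allowed a diffusion part. Shiozawa \cite{Sh15,Sh16} obtained criteria and escape rates which also involve the growth of the coefficients and the range of the jumps.

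There is a wide gap between $r\log r$ and the growth $r^2\log r$ permitted by \eqref{Gr}. Grigor'yan's proof cannot close it, because it rests on a uniqueness class for the heat equation, and this class fails already on $\mathbb Z$ (see Huang \cite{Hu12}). For weighted graphs the gap was closed by Folz \cite{Fo}, with other proofs and weaker hypotheses in \cite{Hu14,HKS}. A version of \eqref{HQ} for graphs is due to Huang and Shiozawa \cite{HS}. These arguments replace each edge by an interval or by a chain of short edges. As far as we know, the following two questions have remained open.
\begin{itemize}
\item Does \eqref{Gr} rule out explosion for general Dirichlet forms with jumps?
\item What is the exact escape rate allowed by a volume bound, constant included?
\end{itemize}
We answer them in the next two subsections.

\subsection{The volume test for non-local forms}

From now on $M$ is a locally compact separable metric space and $m$ is a Radon measure with full support. Let $(\cE,\cF)$ be a regular symmetric Dirichlet form on $L^2(m)$ without killing part, and let $(X_t,\mP_x)$ be its Hunt process, with lifetime $\zeta$. Elements of $\cF$ are always taken quasi-continuous. The Beurling-Deny formula (see \cite[Sections 3.2 and 4.5]{FOT}) reads
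$$
\cE(f,g)=\Gamma(f,g)(M)+\frac12\iint\big(f(x)-f(y)\big)\big(g(x)-g(y)\big)J(\dif x,\dif y).
$$
Here $\Gamma$ is the energy measure of the strongly local part, $\Gamma(f):=\Gamma(f,f)$, and $J$ is a symmetric measure off the diagonal. For the generator $\Delta$ on a manifold, $\Gamma(f)=|\nabla f|^2m$ and $J=0$.

\begin{definition}[Adapted function]\label{Def}
Let $\kappa\in(0,\infty]$. A continuous function $\rho:M\to\mR_+$ is called $\kappa$-adapted if for every $R>0$ we have $(R-\rho)^+\in\cF$ and, as measures in $x$,
\begin{align}\label{Ad}
\Gamma\big((R-\rho)^+\big)(\dif x)+\int_{y\in M}\big((\rho(y)-\rho(x))^+\wedge\kappa\big)^2J(\dif x,\dif y)\leq m(\dif x).
\end{align}
In this case we put $V(r):=\e\vee m(\rho\leq r)$, which is finite.
\end{definition}

Our first main result is the following.

\begin{theorem}[Volume test]\label{Main}
Suppose that $\rho$ is $\kappa$-adapted for some $\kappa\in(0,\infty]$ and that \eqref{Gr} holds. Then $\mP_x(\zeta=\infty)=1$ for $m$-almost all $x$.
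\end{theorem}

\begin{remark}
A constant factor on the right of \eqref{Ad} can be removed by rescaling $\rho$ and $\kappa$. So one may take for $\rho$ a multiple of the distance from a point in the setting of \cite{GHM}, or in any intrinsic metric with compact balls that generates the topology (see \cite{FLW}). Theorem \ref{Main} thus contains the tests of \cite{Gr86,St} and the test of \cite{HKS} for graphs with finite balls. Condition \eqref{Ad} does not restrict the jumps that decrease $\rho$. It is therefore weaker than the usual adaptedness, on graphs as well.
\end{remark}

\begin{example}
Let $\phi$ be a locally bounded measurable function on $\mR^d$, and let $k\geq0$ be a symmetric measurable function with $\sup_x\int(1\wedge|x-y|^2)k(x,y)\dif y<\infty$. Put
$$
m(\dif x)=\e^{\phi(x)}\dif x,\quad \Gamma=0,\quad J(\dif x,\dif y)=\e^{\phi(x)\wedge\phi(y)}k(x,y)\dif x\dif y,
$$
and let $\cF$ be the closure of the compactly supported Lipschitz functions. A multiple of $|x|$ is $\kappa$-adapted for some $\kappa>0$. Hence there is no explosion if $\phi(x)\leq C(1+|x|^2)\log(2+|x|)$. The finiteness of \eqref{GHM} covers $\phi(x)\leq C(1+|x|)\log(2+|x|)$.
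\end{example}

\subsection{The escape rate}

Let $\cV$ be the set of non-decreasing functions $v:\mR_+\to[1,\infty)$. For $v\in\cV$ and $R>0$, we call a measurable function $h:[0,R]\to(0,\infty)$ \emph{admissible} if $\int_0^rh\leq v(r)$ for all $r\leq R$. Define
$$
\Psi_v(R):=\inf\left\{\int_0^R\frac{\dif x}{h(x)}:\ h\text{ is admissible}\right\}.
$$
Lemma \ref{LePsi} below shows that $\Psi_v(R)\geq\frac12\int_0^Rr\,\dif r/v(r)$. Let $\tau_R\leq\zeta$ be the first exit time of $X$ from $\{\rho<R\}$. Our second main result is the following.

\begin{theorem}[Escape rate]\label{Main2}
Let $\rho$ be $\infty$-adapted, and suppose that for some $p>2$,
\begin{align}\label{Tail}
\int_{y\in M}\1_{\rho(y)-\rho(x)>\kappa}\,J(\dif x,\dif y)\leq C\kappa^{-p}m(\dif x),\quad\forall\kappa\geq1.
\end{align}
Let $v\in\cV$ satisfy
\begin{align}\label{Vol}
\limsup_{r\to\infty}\frac{\log V(r)}{v(r)}\leq1,\qquad\int^\infty\frac{r\,\dif r}{v(r)}=\infty.
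\end{align}
\begin{enumerate}[(i)]
\item If $v(r)/\log\log r\to\infty$, then for $m$-almost all $x$, $\mP_x$-almost surely,
\begin{align}\label{Rate}
\liminf_{R\to\infty}\frac{\tau_R}{\Psi_v(R)}\geq1,\quad\text{and hence}\quad\limsup_{t\to\infty}\frac{\Psi_v(\rho(X_t))}{t}\leq1.
\end{align}
\item If only $v(r)\geq\log\log r$ for large $r$, then \eqref{Rate} holds with $c\Psi_v$ in place of $\Psi_v$, where $c>0$ is an absolute constant.
\item The bound in (i) is attained. For every $v\in\cV$ with $v(r)/\log r\to\infty$ and $\int^\infty r\,\dif r/v(r)=\infty$, there is a diffusion on $\mR_+$ that satisfies the above assumptions and has $\liminf_{R\to\infty}\tau_R/\Psi_v(R)=1$ almost surely.
\end{enumerate}
\end{theorem}

Part (ii) is \eqref{HQ} for general Dirichlet forms. To our knowledge, the optimal constant in (i) is new even on manifolds. We do not claim that it is optimal for polynomial or slower volume growth, which (iii) excludes.

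\begin{example}
If $v(r)/r$ is non-increasing, then $h\equiv v(R)/R$ is optimal by the Cauchy-Schwarz inequality, and $\Psi_v(R)=R^2/v(R)$.

Suppose instead that $v$ is convex and $C^1$, with $v(r_1)=r_1v'(r_1)$ for some $r_1>0$. Then $h_0(x):=v'(x\vee r_1)$ is optimal for every $R\geq r_1$. Indeed, $h_0$ is admissible and $1/h\geq2/h_0-h/h_0^2$. For admissible $h$, integration by parts gives $\int_0^R(h-h_0)h_0^{-2}\leq0$.

Thus, if $\log V(r)\leq(\mu+o(1))r^a$ with $\mu>0$, the choice $v=1+\mu r^a$ yields
$$
\limsup_{t\to\infty}\frac{\rho(X_t)^{2-a}}{t}\leq
\begin{cases}\mu,&0<a\leq1,\\ \mu a(2-a),&1<a<2,\end{cases}
$$
and $\limsup_{t\to\infty}t^{-1}\log\rho(X_t)\leq2\mu$ for $a=2$. By (iii), none of these constants can be lowered.
\end{example}

\subsection{The role of the superposition principle}

We explain the idea on a manifold. The resolvent equation $\lambda g-\Delta g=f$ can be written as
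$$
\mathrm{div}(g\nabla\ell)=f-\lambda g,\qquad\ell:=-\log g.
$$
This is a stationary continuity equation. It describes particles that are born with density $f$, follow $\nabla\ell$, and die at rate $\lambda$. Along their paths $\dot\rho^2\leq\dot\ell$. A ball of volume $V$ has little room for particles where $g\ll1/V$, so most paths also satisfy $\ell\leq\log V(\rho)$, up to a small error. These two constraints say that a particle needs a time of about $\Psi_{\log V}(R)$ to reach distance $R$.

For a general Dirichlet form the current of $g$ has a jump part, and there is no flow for the particles to follow. We map the current to the plane by $(\rho,g)$, where it solves a non-local Fokker-Planck equation with merely measurable coefficients. The superposition principle of R\"ockner, Xie and Zhang \cite{RXZ}, which extends that of Ambrosio \cite{Am} to such equations, then supplies the paths. The resulting process is not the image of $X$, but it loses the same mass at the boundary, and $g$ decreases along it.

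Several ingredients come from elsewhere. Flows on graphs were linked to transience by Lyons \cite{Ly}. The closest precedent for our argument is Vir\'ag's paper \cite{Vi}, where a flow is decomposed into paths to get sharp volume bounds for the hitting times of discrete-time walks. We also recall a recent use of such decompositions for Lane-Emden inequalities on graphs, by Gu, Hao, Huang and Sun. Transferring a continuity equation to Euclidean space through a family of functions is a device of Ambrosio and Trevisan \cite{AT}. Restarting a process to make a resolvent equation stationary is taken from Kurtz and Stockbridge \cite{KS}.

\medskip

In Section 2 we construct the planar process. In Section 3 we use it to estimate exit times and prove Theorem \ref{Main}. Theorem \ref{Main2} is proved in Section 4. Our notation is as follows.
\begin{itemize}
\item $\mR_+:=[0,\infty)$, and $|N|$ is the Lebesgue measure of a set $N\subset\mR$.
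\item $Z_\#\mu$ is the image of a measure $\mu$ under a map $Z$, and $\mu(\Phi):=\int\Phi\,\dif\mu$.
\item $G_\lambda$ is the resolvent of $X$, and $\mP_f:=\int\mP_x\,f(x)m(\dif x)$.
\item $C$ stands for constants that may differ from one line to the next.
\end{itemize}

\section{Proof of Theorem \ref{Main}: The current process}

We shall use the following special case of \cite[Theorem 1.5]{RXZ}.

\begin{theorem}[Superposition principle]\label{SP}
Let $b:\mR^d\to\mR^d$ be bounded and measurable, and let $\nu_z(\dif z')$ be a kernel with $\nu_z(\{z\})=0$ and $\sup_z\int|z'-z|\nu_z(\dif z')<\infty$. Put
\begin{align}\label{Gen}
\sL\Phi(z):=b(z)\cdot\nabla\Phi(z)+\int\big(\Phi(z')-\Phi(z)\big)\nu_z(\dif z').
\end{align}
Suppose that a probability measure $\mu$ satisfies $\mu(\sL\Phi)=0$ for all $\Phi\in C_c^2(\mR^d)$. Then the martingale problem for $(\sL,C_c^2(\mR^d))$ has a c\`adl\`ag solution $Y$ such that $Y_t$ has law $\mu$ for every $t\geq0$.
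\end{theorem}

This is the case of a zero diffusion matrix and a constant curve of measures. The growth assumption of \cite{RXZ} holds because compensating the small jumps changes $b$ by a bounded amount, and because $\log(1+s)\leq s$.

\subsection{Projection}

In this section and in Subsection \ref{SubExc} we fix $\kappa<\infty$, a $\kappa$-adapted function $\rho$, numbers $\lambda>0$ and $0<L<R$, and a bounded probability density $f$ that vanishes on $\{\rho>L\}$. Let
$$
g(x):=\mE_x\int_0^{\tau_R}\e^{-\lambda t}f(X_t)\dif t,\qquad
\cF_R:=\{\varphi\in\cF:\varphi=0\text{ q.e. on }\{\rho\geq R\}\}.
$$
By \cite[Theorems 4.4.1 and 4.4.2]{FOT}, $g\in\cF_R$ and
\begin{align}\label{Res}
\cE(g,\varphi)+\lambda\int g\varphi\,\dif m=\int f\varphi\,\dif m,\quad\forall\varphi\in\cF_R.
\end{align}
We take a Borel quasi-continuous version with $0\leq g\leq K:=\|f\|_\infty/\lambda$ and $g=0$ on $\{\rho\geq R\}$. The quantity to be estimated is
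$$
q:=\mE_f\,\e^{-\lambda\tau_R}=1-\lambda\int g\,\dif m,
$$
where the second equality uses the symmetry of the killed resolvent. Since $J$ is symmetric,
\begin{align}\label{Sym}
\cE(g,\varphi)=\Gamma(g,\varphi)(M)+\iint\big(g(x)-g(y)\big)^+\big(\varphi(x)-\varphi(y)\big)J(\dif x,\dif y).
\end{align}

Write $\rho_R:=\rho\wedge R$ and $\Gamma(\cdot,\rho_R):=-\Gamma(\cdot,(R-\rho)^+)$. Consider the map
$$
Z:=(\rho_R,g):M\to Q:=[0,R]\times[0,K].
$$
Points of $Q$ are written $z=(r,u)$ and $z'=(r',u')$, and $z_*:=(R,0)$. Define the finite measures
$$
\theta:=Z_\#(fm),\qquad\pi_0:=Z_\#(gm),\qquad B_0:=Z_\#\Gamma(\rho_R),
$$
$$
B_1:=-Z_\#\Gamma(g,\rho_R),\qquad B_2:=-Z_\#\Gamma(g),
$$
and let $\cJ$ be the image of $(g(x)-g(y))^+J(\dif x,\dif y)$ under $Z\times Z$. Then $B_2\leq0$, and $\cJ$ is carried by $\{u'<u\}$. Since $g$ and $(R-\rho)^+$ belong to $\cF$, the Cauchy-Schwarz inequality gives $\iint|z'-z|\,\dif\cJ<\infty$.

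To close the flow, we add a point $o:=(-1,-1)$ and set
$$
\widehat\cJ:=\cJ+\delta_o\otimes\theta+(\lambda\pi_0+q\delta_{z_*})\otimes\delta_o.
$$

\begin{lemma}\label{LeBal}
For every $\Phi\in C^1(\mR^2)$,
\begin{align}\label{Bal}
B_1(\partial_r\Phi)+B_2(\partial_u\Phi)+\iint\big(\Phi(z')-\Phi(z)\big)\widehat\cJ(\dif z,\dif z')=0.
\end{align}
\end{lemma}
\begin{proof}
The function $\varphi:=\Phi(Z)-\Phi(z_*)$ is a $C^1$ function of the bounded elements $(R-\rho)^+$ and $g$ of $\cF$, and it vanishes where both vanish. Hence $\varphi\in\cF_R$. By \eqref{Sym} and the chain rule \cite[Theorem 3.2.2]{FOT},
$$
-\cE(g,\varphi)=B_1(\partial_r\Phi)+B_2(\partial_u\Phi)+\iint\big(\Phi(z')-\Phi(z)\big)\dif\cJ.
$$
Since $\theta$ has mass $1$ and $\lambda\pi_0$ has mass $1-q$,
$$
\int(f-\lambda g)\varphi\,\dif m=\theta(\Phi)-\lambda\pi_0(\Phi)-q\Phi(z_*)=\iint\big(\Phi(z')-\Phi(z)\big)\dif(\widehat\cJ-\cJ).
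$$
Add the two identities and use \eqref{Res}.
\end{proof}

The outward part of the current, long jumps excluded, is the measure
$$
\Pi(\dif z):=B_1^+(\dif z)+\int_{z'\in Q}\1_{0<r'-r\leq\kappa}\,(r'-r)\,\cJ(\dif z,\dif z').
$$
The next lemma shows that it is small where $g$ is small compared with the inverse volume. This is the only place where volume enters.

\begin{lemma}\label{LeBad}
Let $\eps\in(0,1)$, and let $w:\mR_+\to\mR_+$ be non-decreasing with $I:=\int\e^{-w(\rho)}\dif m<\infty$. Put
\begin{align}\label{Bad}
\cB:=\big\{(r,u)\in Q:\ (u/K)^{1-\eps}<\e^{-w(r)}\big\}.
\end{align}
Then $\Pi(\cB)\leq(KI/\eps)^{1/2}$.
\end{lemma}
\begin{proof}
For $\eta>0$ take $\varphi=(g+\eta)^\eps-\eta^\eps\in\cF_R$ in \eqref{Res}. As $0\leq\varphi\leq K^\eps$, we get $\cE(g,\varphi)\leq K^\eps$. If $g(x)>g(y)$, then by concavity
$$
\varphi(x)-\varphi(y)\geq\eps(g(x)+\eta)^{\eps-1}\big(g(x)-g(y)\big).
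$$
Using \eqref{Sym} and the chain rule, and letting $\eta\downarrow0$, we obtain
\begin{align}\label{En}
\int g^{\eps-1}\dif\Gamma(g)+\iint_{g(x)>g(y)}g(x)^{\eps-1}\big(g(x)-g(y)\big)^2\dif J\leq\frac{K^\eps}{\eps}.
\end{align}
In particular $\Gamma(g)$, and hence $\Gamma(g,\rho_R)$, does not charge $\{g=0\}$.

Put $\Delta(x,y):=(\rho(y)-\rho(x))^+\wedge\kappa$. Whenever $0<\rho_R(y)-\rho_R(x)\leq\kappa$, this difference is at most $\Delta(x,y)$. Therefore
$$
\Pi(\cB)\leq\int\1_\cB(Z)\,\dif|\Gamma(g,\rho_R)|+\iint\1_\cB(Z(x))\big(g(x)-g(y)\big)^+\Delta(x,y)\,\dif J.
$$
By the Cauchy-Schwarz inequality, \eqref{En} and \eqref{Ad},
$$
\Pi(\cB)^2\leq\frac{K^\eps}{\eps}\int\1_\cB(Z)\,g^{1-\eps}\,\dif m.
$$
Finally $\rho_R=\rho$ on $\{g>0\}$, so the last integrand is at most $K^{1-\eps}\e^{-w(\rho)}$.
\end{proof}

\subsection{Superposition}

We are free to choose the clock of the planar process, and we choose one that makes the coefficients bounded. Let
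$$
\pi(\dif z):=\big(B_0+|B_1|+|B_2|\big)(\dif z)+\int_{z'}|z'-z|\,\widehat\cJ(\dif z,\dif z').
$$
This is a finite measure on $Q\cup\{o\}$, with total mass $|\pi|>0$. Let $b_i:=\dif B_i/\dif\pi$ for $i=0,1,2$, and disintegrate
$$
\widehat\cJ(\dif z,\dif z')=\pi(\dif z)\,\nu_z(\dif z').
$$
We take versions that vanish for $z\notin Q\cup\{o\}$, with $\nu_z$ carried by $(Q\cup\{o\})\setminus\{z\}$, and with $|b_i|\leq1$ and $\int|z'-z|\nu_z(\dif z')\leq1$ everywhere.

\begin{lemma}\label{LeCoef}
For $\pi$-almost all $z=(r,u)\in Q$ we have $b_2(z)\leq0$, $b_1(z)^2\leq b_0(z)|b_2(z)|$ and
\begin{align}\label{Kill}
u\,b_0(z)+\int_Q\1_{0<r'-r\leq\kappa}\,\frac{u(r'-r)^2}{u-u'}\,\nu_z(\dif z')\leq\frac{\nu_z(\{o\})}{\lambda}.
\end{align}
\end{lemma}
\begin{proof}
For each rational $s$, the measure $B_0-2sB_1-s^2B_2$ is the image of $\Gamma(\rho_R+sg)$, so it is non-negative. This gives the first two claims.

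Multiply the left side of \eqref{Kill} by $\pi(\dif z)$. The factor $u-u'$ cancels the density $(g(x)-g(y))^+$ in the definition of $\cJ$. The result is therefore dominated by the image under $Z$ of
$$
g(x)\Big(\Gamma(\rho_R)(\dif x)+\int_{y\in M}\Delta(x,y)^2J(\dif x,\dif y)\Big).
$$
By \eqref{Ad} this image is at most $\pi_0$, and $\lambda\pi_0(\dif z)\leq\nu_z(\{o\})\pi(\dif z)$.
\end{proof}

Define $\sL$ by \eqref{Gen} with $b:=(b_1,b_2)$. Identity \eqref{Bal} says that $\pi(\sL\Phi)=0$. By Theorem \ref{SP}, on some probability space with measure $\bP$ there is a c\`adl\`ag solution $Y_t=(r_t,u_t)$ of the martingale problem for $\sL$, all of whose marginals equal $\pi/|\pi|$. Its paths stay in the compact set $Q\cup\{o\}$.

By \cite[Theorem II.2.42]{JS}, $Y$ is a semimartingale without continuous martingale part, and its jumps have compensator $\nu_{Y_{s-}}(\dif z')\dif s$. The bound on $\nu$ shows that $Y$ has finite variation and
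\begin{align}\label{FV}
Y_t=Y_0+\int_0^tb(Y_s)\dif s+\sum_{s\leq t}\Delta Y_s.
\end{align}
Since the marginals are constant, for measurable $F\geq0$ and $T>0$,
\begin{align}\label{Stat}
\bE\int_0^TF(Y_s)\dif s=\frac{T}{|\pi|}\pi(F),\qquad
\bE\sum_{s\leq T,\,\Delta Y_s\neq0}F(Y_{s-},Y_s)=\frac{T}{|\pi|}\widehat\cJ(F).
\end{align}
We shall not need $Y$ to be Markov or stationary.

\section{Proof of Theorem \ref{Main}: Exit times}

\subsection{The variational problem}

We first collect the properties of $\Psi_v$.

\begin{lemma}\label{LePsi}
Let $v\in\cV$ and $R>0$.
\begin{enumerate}[(i)]
\item $R^2/v(R)\leq\Psi_v(R)\leq R^2$, and $\Psi_{cv}=\Psi_v/c$ for $c\geq1$.
\item $\Psi_v(R)\geq\frac12\int_0^Rr\,\dif r/v(r)$.
\item Let $N\subset[0,R]$ be a Borel set with $|N|\leq a$, where $a>0$. Let $h>0$ be measurable on $[0,R]\setminus N$, with $\int_{[0,r]\setminus N}h\leq v(r)$ for all $r\leq R$. Then for every $\eps\in(0,1)$,
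$$
\int_{[0,R]\setminus N}\frac{\dif x}{h(x)}\geq(1-\eps)\Psi_v(R)-\frac{a^2}{\eps}.
$$
\item $\Psi_v$ is non-decreasing and continuous.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The lower bound is the Cauchy-Schwarz inequality. For the upper bound take $h\equiv1/R$. The scaling is clear.

(ii) For admissible $h$, the Cauchy-Schwarz inequality gives
$$
\frac{r^4}{4}=\Big(\int_0^rx\,\dif x\Big)^2\leq v(r)\int_0^r\frac{x^2}{h(x)}\dif x.
$$
Multiply by $4r^{-3}/v(r)$ and integrate over $r\in(0,R)$. Fubini's theorem yields $\int_0^Rr\,\dif r/v(r)\leq2\int_0^R\dif x/h$.

(iii) Since $v\geq1$, the function equal to $(1-\eps)h$ off $N$ and to $\eps/a$ on $N$ is admissible. Hence $\Psi_v(R)\leq(1-\eps)^{-1}\int_{[0,R]\setminus N}\dif x/h+a^2/\eps$.

(iv) Restrictions of admissible functions are admissible, so $\Psi_v$ is non-decreasing. By (iii) with $N=(R,R+a]$, we have $(1-\eps)\Psi_v(R+a)\leq\Psi_v(R)+a^2/\eps$ for all $R,a,\eps$. This implies continuity.
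\end{proof}

\subsection{Excursions}\label{SubExc}

Both main theorems follow from the next estimate.

\begin{proposition}\label{Key}
Let $\kappa,\rho,\lambda,L,R,f$ be as in Section 2, and let $\eps,w,I$ be as in Lemma \ref{LeBad}. Let $v\in\cV$ satisfy
\begin{align}\label{vw}
\frac{w(r)}{1-\eps}+1+\lambda\kappa r\leq v(r),\quad\forall r\in[L,R],
\end{align}
and put $\Theta:=(1-\eps)\Psi_v(R)-4L^2/\eps$. Then
\begin{align}\label{Est}
\mE_f\,\e^{-\lambda\tau_R}\leq\e^{-\lambda\Theta}+\Big(\frac{\|f\|_\infty I}{\eps\lambda L^2}\Big)^{1/2}
+\iint_{\rho(y)>L\vee(\rho(x)+\kappa)}G_\lambda f(x)\,J(\dif x,\dif y).
\end{align}
\end{proposition}
\begin{proof}
The point $o$ is at positive distance from $Q$. So the path of $Y$ consists of stays at $o$ and of excursions in $Q$, finitely many in each bounded time interval. Let $\sigma_1<\sigma_2<\cdots$ be the times of the jumps from $o$ to $Q$, and let $\sigma_n'\leq\infty$ be the first return to $o$ after $\sigma_n$. By \eqref{FV} and \eqref{Stat}, almost surely $r_{\sigma_n}\leq L$, the coordinate $u$ is non-increasing on $[\sigma_n,\sigma_n')$, and $u$ decreases strictly at every jump inside $Q$.

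Let $O$ be the random measure on the time axis given by
$$
O(\dif s):=b_1(Y_s)^+\dif s+\sum_{t:\ Y_{t-},Y_t\in Q,\ 0<\Delta r_t\leq\kappa}\Delta r_t\,\delta_t(\dif s).
$$
By \eqref{Stat}, for the set $\cB$ in \eqref{Bad},
\begin{align}\label{EO}
\bE\int_{(0,T]}\1_\cB(Y_{s-})\,O(\dif s)=\frac{T}{|\pi|}\Pi(\cB).
\end{align}

\medskip
\noindent{\bf Step 1: The action has an exponential tail.}
Fix $n$ and write $\sigma=\sigma_n$, $\sigma'=\sigma_n'$. For $s\in(\sigma,\sigma')$ with $u_{s-}>0$, put
$$
k_s:=\begin{cases}
\dfrac{|b_2(Y_s)|}{u_s\,b_1(Y_s)},&\text{if }\Delta Y_s=0\text{ and }b_1(Y_s)>0,\\[3mm]
\dfrac{1-u_s/u_{s-}}{\Delta r_s},&\text{if }\Delta r_s>0,
\end{cases}
$$
and $k_s:=0$ in all other cases. Then $k_s\,O(\dif s)\leq-\dif u_s/u_{s-}$. Each jump contributes at most $1$ to the right side, and $1-y\leq-\log y$. Hence for $t\in(\sigma,\sigma')$ with $u_{t-}>0$,
\begin{align}\label{Lev}
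\int_{(\sigma,t]}k_s\,O(\dif s)\leq\log\frac{K}{u_{t-}}+1.
\end{align}
Define the action of the excursion by
$$
A_t:=\int_{(\sigma,t]}\1_{u_{s-}>0}\,\frac{O(\dif s)}{k_s+\lambda\kappa},\quad t\in[\sigma,\sigma').
$$
By Lemma \ref{LeCoef}, the continuous part of $A$ has density at most $u_sb_0(Y_s)$. At a jump time of $A$ we have $0<\Delta r_s\leq\kappa$ and $k_s>0$, so that
$$
\lambda\Delta A_s\leq\frac{\lambda\Delta r_s}{k_s+\lambda\Delta r_s}<1.
$$
Since $\e^y-1\leq y/(1-y)$ for $0\leq y<1$,
$$
\e^{\lambda\Delta A_s}-1\leq\frac{\lambda\Delta r_s}{k_s}=\lambda\,\frac{u_{s-}(\Delta r_s)^2}{u_{s-}-u_s}.
$$
Consider $S_t:=\e^{\lambda A_t}\1_{t<\sigma'}$ for $t\geq\sigma$. It jumps to $0$ at rate $\nu_{Y_t}(\{o\})$. By the last display and \eqref{Kill}, its compensator is non-increasing. So $S$ is a non-negative local supermartingale that starts from $1$ at time $\sigma$. The maximal inequality gives
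\begin{align}\label{Exp}
\bP\big(\sigma\leq T,\ A_{\sigma'-}\geq\Theta\big)\leq\e^{-\lambda\Theta}\,\bP(\sigma\leq T).
\end{align}

\medskip
\noindent{\bf Step 2: A crossing needs action.}
We call an excursion \emph{successful} if it ends with a jump from $z_*$ to $o$. We call it \emph{regular} if
\begin{enumerate}[(a)]
\item it has no jump with $\Delta r_s>\kappa$ and $r_s>L$ at a time $s\in(\sigma,\sigma')$;
\item $\int_{(\sigma,\sigma')}\1_\cB(Y_{s-})O(\dif s)\leq L$.
\end{enumerate}
We claim that $A_{\sigma'-}\geq\Theta$ on every successful regular excursion.

Let $\bar r_t:=L\vee\sup_{\sigma\leq s\leq t}r_s$. Then $\bar r_\sigma=L$ and $\bar r_{\sigma'-}=R$. The measure $\dif\bar r$ is dominated by the positive variation of $r$, and it has no atom at a time when $r_s\leq L$. By \eqref{FV} and (a),
\begin{align}\label{Dom}
\dif\bar r\leq O\quad\text{on }(\sigma,\sigma').
\end{align}
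For $x\in(L,R)$ let $t(x):=\inf\{t:\bar r_t\geq x\}\in(\sigma,\sigma')$. The map $t(\cdot)$ is non-decreasing and carries Lebesgue measure to $\dif\bar r$. Moreover $r_{t(x)-}\leq x$. Put
$$
N:=[0,L]\cup\{R\}\cup\{x\in(L,R):Y_{t(x)-}\in\cB\},
$$
and $h(x):=k_{t(x)}+\lambda\kappa$ for $x\in[0,R]\setminus N$. By \eqref{Dom} and (b), $|N|\leq2L$.

Let $x\in[0,R]\setminus N$. Then $u_{t(x)-}>0$ and, since $w$ is non-decreasing,
$$
(1-\eps)\log\frac{K}{u_{t(x)-}}\leq w(r_{t(x)-})\leq w(x).
$$
Together with \eqref{Dom}, \eqref{Lev} and \eqref{vw}, this gives
$$
\int_{[0,x]\setminus N}h\leq\int_{(\sigma,t(x)]}k_s\,O(\dif s)+\lambda\kappa x\leq\frac{w(x)}{1-\eps}+1+\lambda\kappa x\leq v(x).
$$
The inequality between the two ends extends to every $x\in[0,R]$: approach the supremum of $[0,x]\setminus N$ and use that $v$ is non-decreasing. By \eqref{Dom} and Lemma \ref{LePsi}(iii) with $a=2L$,
$$
A_{\sigma'-}\geq\int_{[0,R]\setminus N}\frac{\dif x}{h(x)}\geq\Theta.
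$$
This proves the claim.

\medskip
\noindent{\bf Step 3: Counting.}
Since $\pi_0(\{u=0\})=0$, we have $\widehat\cJ(\{z_*\}\times\{o\})=q$. Also $\widehat\cJ(\{o\}\times Q)=1$. By \eqref{Stat}, the expected number of jumps from $z_*$ to $o$ during $(0,T]$ is $qT/|\pi|$, and $\sum_n\bP(\sigma_n\leq T)=T/|\pi|$.

All of these jumps, except possibly one, end a successful excursion contained in $(0,T]$. By Step 2, such an excursion has action at least $\Theta$, or violates (b), or violates (a). We bound the expected numbers of excursions of these three kinds by \eqref{Exp}, \eqref{EO} and \eqref{Stat}, respectively. This gives
$$
\frac{qT}{|\pi|}\leq1+\frac{T}{|\pi|}\Big(\e^{-\lambda\Theta}+\frac{\Pi(\cB)}{L}+\cJ\big(r'>L\vee(r+\kappa)\big)\Big).
$$
Divide by $T/|\pi|$ and let $T\to\infty$. Lemma \ref{LeBad} bounds the second term in the bracket. The third is at most the double integral in \eqref{Est}, because $(g(x)-g(y))^+\leq G_\lambda f(x)$. The proof is complete.
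\end{proof}

\subsection{Non-explosion}

The definition of $V$ gives $m(V(\rho)\leq y)\leq y$ for all $y>0$. Summing over the sets $\{\e^j\leq V(\rho)<\e^{j+1}\}$, we see that
\begin{align}\label{Int}
I_\eps:=\int V(\rho)^{-1-\eps}\dif m<\infty,\quad\forall\eps>0.
\end{align}

\begin{proof}[Proof of Theorem \ref{Main}]
An $\infty$-adapted function is $1$-adapted, so we may assume $\kappa<\infty$. Let $f$ be the normalized indicator of a set $\{\rho\leq n\}$ of positive measure. We apply Proposition \ref{Key} with $L\geq n$ and
$$
\lambda=1,\quad\eps=\tfrac12,\quad w=2\log V,\quad v(r)=4\log V(r)+1+\kappa r.
$$
We first check that $\Psi_v(R)\to\infty$. If $\log V(r)\geq r$ for all large $r$, this follows from \eqref{Gr} and Lemma \ref{LePsi}(ii). Otherwise $v(R_j)\leq CR_j$ along a sequence $R_j\to\infty$, and Lemma \ref{LePsi}(i) applies.

Since $\tau_R\leq\zeta$, letting $R\to\infty$ in \eqref{Est} gives
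$$
\mE_f\,\e^{-\zeta}\leq\frac{(2\|f\|_\infty I_1)^{1/2}}{L}+\iint_{\rho(y)>L}\1_{\rho(y)-\rho(x)>\kappa}\,G_1f(x)\,J(\dif x,\dif y).
$$
By \eqref{Ad}, the measure $\1_{\rho(y)-\rho(x)>\kappa}G_1f(x)J(\dif x,\dif y)$ has total mass at most $\kappa^{-2}\int G_1f\,\dif m\leq\kappa^{-2}$. So the right side tends to $0$ as $L\to\infty$, and $\mP_f(\zeta=\infty)=1$. As $n$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{Main2}}

\noindent{\bf Proof of (i) and (ii).}
Fix $\eps\in(0,1/20]$ and suppose that
\begin{align}\label{LL}
\liminf_{r\to\infty}\frac{v(r)}{\log\log r}>\frac{4}{\eps^2}.
\end{align}
Let $f$ be the normalized indicator of a set $\{\rho\leq n\}$ of positive measure. We shall show that $\mP_f$-almost surely
\begin{align}\label{Goal}
\liminf_{R\to\infty}\frac{\tau_R}{\Psi_v(R)}\geq\frac{1-10\eps}{1+\eps}.
\end{align}
Part (i) then follows by letting $\eps\to0$ and $n\to\infty$. Its second inequality is a consequence of the first, since $\tau_{\rho(X_t)}\leq t$. Part (ii) follows by applying \eqref{Goal} with $\eps=1/20$ to the function $2000v$.

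Write $\Psi:=\Psi_v(R)$, which tends to infinity by \eqref{Vol} and Lemma \ref{LePsi}(ii). Fix $\beta\in(1/p,1/2)$. For large $R$ choose
$$
\Lambda:=\frac2\eps\log\log\Psi,\qquad\lambda:=\frac\Lambda\Psi,\qquad L:=\frac\eps2\sqrt\Psi,\qquad\kappa:=\Psi^\beta,
$$
and $w:=(1+\eps)\log V+2\Lambda$. Then $I=I_\eps\e^{-2\Lambda}$ by \eqref{Int}, and $n\leq L<R$ because $\Psi\leq R^2$.

Let $r\in[L,R]$, with $R$ large. By \eqref{Vol} and \eqref{LL},
$$
\log V(r)\leq(1+\eps)v(r),\qquad2\Lambda\leq\eps v(r),\qquad1\leq\eps v(r).
$$
Lemma \ref{LePsi} gives $r^2\leq\Psi v(r)$, and $v\geq1$, so that
$$
\lambda\kappa r\leq\Lambda\Psi^{\beta-1/2}v(r)\leq\eps v(r).
$$
Therefore
$$
\frac{w(r)}{1-\eps}+1+\lambda\kappa r\leq\Big(\frac{(1+\eps)^2+\eps}{1-\eps}+2\eps\Big)v(r)\leq(1+7\eps)v(r).
$$
We can thus apply Proposition \ref{Key} to $(1+7\eps)v$, for which
$$
\Theta=\frac{1-\eps}{1+7\eps}\Psi-\eps\Psi\geq(1-9\eps)\Psi.
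$$
The first term in \eqref{Est} is at most $\e^{-(1-9\eps)\Lambda}$. Since $\lambda L^2=\eps^2\Lambda/4$, the second is at most $C\e^{-\Lambda}$. By \eqref{Tail}, the third is at most
$$
C\kappa^{-p}\lambda^{-1}\leq C\Psi^{1-\beta p}\leq C\e^{-\Lambda},
$$
because $\beta p>1$ and $\e^\Lambda$ is a power of $\log\Psi$. Here $C$ does not depend on $R$. By Markov's inequality,
$$
\mP_f\big(\tau_R\leq(1-10\eps)\Psi\big)\leq\e^{(1-10\eps)\Lambda}\,\mE_f\,\e^{-\lambda\tau_R}\leq C\e^{-\eps\Lambda}=\frac{C}{(\log\Psi)^2}.
$$
By Lemma \ref{LePsi}(iv), for all large $j$ there is $R_j$ with $\Psi_v(R_j)=(1+\eps)^j$. The Borel-Cantelli lemma shows that almost surely $\tau_{R_j}>(1-10\eps)\Psi_v(R_j)$ for all large $j$. Since $\tau_R$ and $\Psi_v(R)$ are non-decreasing in $R$, we obtain \eqref{Goal}.

\medskip
\noindent{\bf Proof of (iii).}
For a measurable function $H$ with $0\leq H\leq v$, consider
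$$
M=\mR_+,\qquad m(\dif x)=\e^{H(x)}\dif x,\qquad\cE(\varphi,\varphi)=\int_0^\infty|\varphi'|^2\dif m,
$$
with $\cF$ the closure of $C_c^1(\mR_+)$. The function $\rho(x)=x$ is $\infty$-adapted, and $m(\rho\leq r)\leq r\e^{v(r)}$. Since $v(r)/\log r\to\infty$, all the assumptions of (i) hold. The mean exit time of this reflected diffusion satisfies
\begin{align}\label{Mean}
\mE_x\tau_R\leq\iint_{0<y<r<R}\e^{H(y)-H(r)}\dif y\,\dif r,\quad\forall x\geq0.
\end{align}

For each $R$ choose an admissible $h_R$ with $\int_0^R\dif x/h_R\leq\Psi_v(R)+1$. We may take $h_R$ non-decreasing, because the non-decreasing rearrangement preserves this integral and does not increase $\int_0^rh_R$. Then $H_R(r):=\int_0^rh_R$ is convex, so that
\begin{align}\label{Cv}
\iint_{0<y<r<R}\e^{H_R(y)-H_R(r)}\dif y\,\dif r\leq\int_0^R\frac{\dif y}{h_R(y)}\leq\Psi_v(R)+1.
\end{align}
By the Cauchy-Schwarz inequality we also have
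\begin{align}\label{Cs}
\int_0^R\e^{-H_R}\dif r\leq\Big(\int_0^Rh_R\,\e^{-2H_R}\dif r\Big)^{1/2}\Big(\int_0^R\frac{\dif r}{h_R}\Big)^{1/2}\leq\sqrt{\Psi_v(R)+1}.
\end{align}

We now construct $H$ by induction, starting from $R_0:=0$. Suppose that $H$ is defined on $[0,R_{j-1})$, and put $H:=H_{R_j}$ on $[R_{j-1},R_j)$, with $R_j\geq R_{j-1}+1$ to be chosen. Split the integral in \eqref{Mean} into the regions $r<R_{j-1}$, $y<R_{j-1}\leq r$ and $y\geq R_{j-1}$. By \eqref{Cs} and \eqref{Cv},
$$
\mE_x\tau_{R_j}\leq C_j+C_j\sqrt{\Psi_v(R_j)+1}+\Psi_v(R_j)+1,
$$
where $C_j$ depends only on the restriction of $H$ to $[0,R_{j-1})$. Choose $R_j$ so large that the right side is at most $(1+1/j)\Psi_v(R_j)$. Fatou's lemma then gives
$$
\mE_x\Big(\liminf_{R\to\infty}\frac{\tau_R}{\Psi_v(R)}\Big)\leq1.
$$
By (i), this lower limit is at least $1$ almost surely for almost all $x$. Hence it equals $1$, and the proof is complete.\qed

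\end{document}
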